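\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\A{\mathcal{A}}
\def\K{\mathbb{K}}
\def\Z{\mathbb{Z}}
\def\c{\mathbf{c}}
\def\m{\mathfrak{m}}
\def\e{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{define}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The freeness of deformations of the braid arrangement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Abe, Suyama, and Tsujie showed that the cone over an $N$-Ish arrangement is free exactly when $N$ is a nest. We give a combinatorial criterion for the freeness of the cone over an arbitrary finite set of hyperplanes $x_i-x_j=a$ in characteristic zero. The main step is a classification of all free multiplicities on the braid arrangement. It proves a conjecture of DiPasquale and extends it to all graphic arrangements.
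\end{abstract}

\section{Introduction}

Let $\K$ be a field of characteristic $0$, $V$ a finite set, and $x_v$ $(v\in V)$ the coordinates of $\K^V$. Let $A=(A_{ij})_{i\ne j}$ be a family of finite, possibly empty, subsets of $\K$ with $A_{ji}=-A_{ij}$. It defines a \textbf{deformation of the braid arrangement}
\[
\A(A):=\{\{x_i-x_j=a\}\mid i\neq j,\ a\in A_{ij}\}.
\]
The \textbf{cone} $\c\A(A)$ consists of $\{z=0\}$ and the hyperplanes $\{x_i-x_j=az\}$. It is \textbf{free} if its module of logarithmic derivations is free. The degrees of a homogeneous basis are then its \textbf{exponents}.

For $V=\{1,\dots,\ell\}$, the choice $A_{ij}=\{0,1\}$ $(i<j)$ gives the Shi arrangement. The choice $A_{1j}=N_j$ and $A_{ij}=\{0\}$ $(i,j\ge2)$ gives the \textbf{$N$-Ish arrangement}.

\begin{theorem}[{\cite[Theorem 1.3]{AST}}]\label{ish}
The cone over the $N$-Ish arrangement is free if and only if $N$ is a nest, that is, the sets $N_j$ are totally ordered by inclusion. In this case the cone is supersolvable and inductively free.
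\end{theorem}

Freeness has been characterized in several other families. These include the deleted Shi arrangements \cite{Ath}, the arrangements between the Coxeter and Catalan arrangements \cite{ANN,Abe}, and the $\psi$-graphical arrangements \cite{MS,ST}, which include the $N$-Ish arrangements. Abe, Tran, and Tsujie \cite{ATT} proved that the arrangements between Shi and Ish are free, and left open the characterization of freeness in their class of $\psi$-digraphical arrangements. All of these have the form $\A(A)$, up to a trivial factor. For general $A$, supersolvability is characterized in \cite{Zas,LWZ}, and Liang, Wang, and Zhou \cite{LWZ} showed that freeness forces the underlying graph to be chordal.

The sizes $m_{ij}=|A_{ij}|$ form a \textbf{multiplicity}, that is, a symmetric family $m=(m_{ij})_{i\ne j}$ of nonnegative integers. Put $S:=\K[x_v\mid v\in V]$ and $\alpha_{ij}:=x_i-x_j$. For $U\subseteq V$, define
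\[
D(U):=\{\theta\in S^U\mid \theta_i-\theta_j\in\alpha_{ij}^{m_{ij}}S\text{ for all distinct }i,j\in U\}.
\]
Then $D(V)$ is the derivation module of the braid arrangement with multiplicity $m$, and $m$ is called \textbf{free} if $D(V)$ is free. Let $G$ be the graph on $V$ whose edges are the pairs $ij$ with $m_{ij}>0$. Its \textbf{blocks} are its maximal $2$-connected subgraphs, its bridges, and its isolated vertices.

\begin{define}
\begin{enumerate}
\item A vertex $k$ \textbf{fails on} a pair $ij$ if $m_{ki},m_{kj}\ge1$ and $m_{ki}+m_{kj}\ge m_{ij}+2$. It is \textbf{free in} $U\ni k$ if it fails on no pair in $U$.
\item The \textbf{core} of $U$ is what remains after free vertices are deleted one at a time for as long as possible.
\item $m$ is \textbf{balanced} if $m_{ij}\le m_{ik}+m_{jk}+1$ for all distinct $i,j,k$.
\item A symmetric family $\e_{ij}\in\{0,\pm1\}$ is \textbf{signed-eliminable} if there is a linear order on $V$ such that, for distinct $i,j<k$ and $\sigma=\pm1$,
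\[
\text{\rm(E1)}\ \ \e_{ki}=\e_{kj}=\sigma\Rightarrow\e_{ij}=\sigma,\qquad
\text{\rm(E2)}\ \ \e_{ki}=-\e_{ij}=\sigma\Rightarrow\e_{kj}\ne0 .
\]
\item $m$ is of \textbf{ANN type} if it is balanced and $m_{ij}=n_i+n_j+\e_{ij}$ with $n_i\in\Z_{\ge0}$ and $\e$ signed-eliminable.
\end{enumerate}
\end{define}

A vertex that is free in $U$ is free in every subset containing it. Hence the core is the largest subset of $U$ without a free vertex, and it does not depend on any choice. We regard the empty core as being of ANN type.

Multiplicities of ANN type are due to Abe, Nuida, and Numata \cite{ANN}. DiPasquale \cite{DiP} proved that they are the only positive balanced free multiplicities. He conjectured that every positive free multiplicity arises from one of them by adding free vertices \cite[Section 6]{DiP}. The case $|V|=4$ was proved in \cite{DFMS}.

The purpose of this paper is to decide the freeness of $\c\A(A)$ for every $A$. We prove the following two theorems.

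\begin{theorem}\label{mainA}
Put $m_{ij}=|A_{ij}|$. The cone $\c\A(A)$ is free if and only if the following three conditions hold.
\begin{enumerate}
\item If $k$ does not fail on $ij$, then $A_{ik}+A_{kj}\subseteq A_{ij}$.
\item If each of $i,j,k$ fails on the pair formed by the other two, then $A_{ij},A_{jk},A_{ki}$ are arithmetic progressions with the same difference $d$. The sum of their means is $0$ if $m_{ij}+m_{jk}+m_{ki}$ is odd, and $\pm d/2$ if it is even.
\item The core of every block of $G$ is of ANN type.
\end{enumerate}
In this case the exponents of $\c\A(A)$ are $1$ and the exponents of $m$.
\end{theorem}

\begin{theorem}\label{mainB}
A multiplicity $m$ is free if and only if the core of every block of $G$ is of ANN type.

If $m$ is free and $G$ is a single block, the exponents are as follows. Each deleted vertex $v$ contributes $\sum_u m_{vu}$, summed over the vertices present when $v$ is deleted. In a nonempty core, the first vertex contributes $0$, and every other vertex $v$ contributes $\sum_u n_u+\sum_{u<v}\e_{uv}$, summed over vertices of the core.
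\end{theorem}

For complete $G$, Theorem \ref{mainB} is DiPasquale's conjecture. Theorem \ref{mainA} covers all the families above, and in particular settles the freeness problem of \cite{ATT}. The next corollary explains why freeness and supersolvability agree in Theorem \ref{ish}.

\begin{cor}\label{ss}
A free cone $\c\A(A)$ is supersolvable if and only if every block of $G$ has empty core.
\end{cor}

We do not decide whether every free cone $\c\A(A)$ is inductively free.

The paper is arranged as follows. Section 2 describes derivations of low degree. Section 3 shows that freeness forces such derivations to exist. In Sections 4 and 5 we use them to prove that a free multiplicity on a $2$-connected graph has a free vertex or is balanced. Theorem \ref{mainB} is proved in Section 6 and Theorem \ref{mainA} in Section 7.

\section{Derivations of low degree}

We write $X+a$ and $X-a$ for adding and removing a vertex. Adjacency and connectedness refer to $G$, and $\Gamma(X)$ is the set of vertices outside $X$ that are adjacent to $X$. Let $\m_U$ be the prime ideal generated by the $\alpha_{uv}$ with $u,v\in U$.

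The module $D(U)$ is generated by $(1,\dots,1)$ and homogeneous vectors of polynomials in these differences. If $m$ is free, then every $D(U)$ is free, by localization. For $\theta\in D(U)$, let $\mu_{ab}=\mu_{ab}(\theta)\ge m_{ab}$ be the order of vanishing of $\theta_a-\theta_b$ along $\alpha_{ab}=0$. For $p,q\ge1$, the binomial theorem gives
\begin{equation}\label{binom}
\alpha_{ab}^{\,r}\in(\alpha_{ka}^{\,p},\alpha_{kb}^{\,q})\iff r\ge p+q-1 .
\end{equation}
The following lemma is known \cite{ATW2,DiP}.

\begin{lemma}\label{freev}
If $k$ is free in $U$, then $D(U)\to D(U-k)$ is surjective. Consequently $D(U)$ is free if and only if $D(U-k)$ is, and the additional exponent is $\sum_{c\in U-k}m_{kc}$.
\end{lemma}

\begin{proof}
Let $\theta\in D(U-k)$. By \eqref{binom}, $\theta_a-\theta_b\in(\alpha_{ka}^{m_{ka}},\alpha_{kb}^{m_{kb}})$ for all $a,b$. The forms $\alpha_{ka}$ are part of a coordinate system. Comparing coefficients of monomials therefore gives $\theta_k$ with $\theta_k\equiv\theta_a \pmod{\alpha_{ka}^{m_{ka}}}$ for all $a$. The kernel is generated by $\prod_c\alpha_{kc}^{m_{kc}}e_k$.
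\end{proof}

For $f\colon U\to\Z_{\ge0}$, put $|f|:=\sum_u f_u$. We say that $f$ is \textbf{below} $m$ if $f_a+f_b\le m_{ab}$ for all distinct $a,b\in U$. Part (1) of the next lemma is due to \cite{ANN}, and the integrals in the proof come from \cite{BM,FWY}.

\begin{lemma}\label{star}
\begin{enumerate}
\item The multiplicity $f_a+f_b$ is free with exponents $(0,|f|,\dots,|f|)$.
\item Let $f$ be below $m$, and let $\theta\in D(U)$ be homogeneous with entries not all equal. Then $\deg\theta\ge|f|$. If $\deg\theta=|f|$, then the differences $\theta_a-\theta_b$ involve only the $x_u$ with $u\in U$, and there is $y\in\K^U$ such that, for all $a\neq b$:
\begin{enumerate}
\item[(i)] $\mu_{ab}=f_a+f_b$ if and only if $y_a\ne y_b$;
\item[(ii)] if $\mu_{ab}\ge f_a+f_b+2$, then $y$ is constant on $\{a,b\}\cup\supp f$.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Phi(t):=\prod_u(t-x_u)^{f_u}$ and $\zeta_a:=\int_0^{x_a}\Phi\,dt$. For $y\in\K^U$, put $\theta^y:=\partial_y\zeta$, where $\partial_y=\sum_u y_u\,\partial/\partial x_u$. The beta integral gives
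\[
\zeta_a-\zeta_b=\alpha_{ab}^{f_a+f_b+1}H,\qquad H\equiv\lambda\prod_{u\ne a,b}\alpha_{au}^{f_u}\pmod{\alpha_{ab}},
\]
with $\lambda\in\K^\times$. Hence
\[
\theta^y_a-\theta^y_b=(f_a+f_b+1)(y_a-y_b)\alpha_{ab}^{f_a+f_b}H+\alpha_{ab}^{f_a+f_b+1}\partial_yH .
\]
If $y_a=y_b$, then $\partial_yH\equiv H\sum_{u\ne a,b}f_u(y_a-y_u)/\alpha_{au}$ modulo $\alpha_{ab}$. This proves (i) and (ii) for $\theta^y$.

Fix a point with distinct coordinates, and suppose that all entries of $\theta^y$ take the same value $c$ there. With $F(t):=\int_0^t\partial_y\Phi$, we have $\theta^y_a=F(x_a)+y_a\Phi(x_a)$. So $F-c$ has degree at most $|f|$ and vanishes to order at least $f_a$ at each $x_a$. Thus $F-c=\nu\Phi$ for a constant $\nu$. Differentiating gives $y_a=-\nu$ on $\supp f$, and evaluating at $x_a$ gives the same for the other $a$. So $y$ is constant.

It follows that, for fixed $u_0$, the vectors $(1,\dots,1)$ and $\theta^{e_u}$ $(u\ne u_0)$ are independent over $S$. Their degrees add up to $\sum_{a<b}(f_a+f_b)$. By Saito's criterion \cite{Zie}, they form a basis for the multiplicity $f_a+f_b$. Both assertions follow.
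\end{proof}

\section{Blocking sets}

For $X\subseteq V$ and $c\notin X$, put $m_{Xc}:=\max_{t\in X}m_{tc}$. If $X$ is connected, identifying all $x_t$ $(t\in X)$ makes the entries $\theta_t$ $(t\in X)$ of a derivation equal. The result is a derivation for the multiplicity in which $X$ is replaced by one vertex $*$ with $m_{*c}=m_{Xc}$. We call this \textbf{contracting} $X$.

\begin{define}
Let $a,b\notin X$ be distinct.
\begin{enumerate}
\item $X$ \textbf{fails on} $ab$ if $m_{Xa},m_{Xb}\ge1$ and $m_{Xa}+m_{Xb}\ge m_{ab}+2$.
\item $X$ \textbf{blocks} $ab$ if no $\theta\in D(X+a+b)$ satisfies $\theta_a-\theta_b=\alpha_{ab}^{m_{ab}}$. Equivalently, $(\theta_a-\theta_b)/\alpha_{ab}^{m_{ab}}\in\m_{X+a+b}$ for every $\theta\in D(X+a+b)$.
\item $X$ is \textbf{thin} if $m_{st}\le1$ for all distinct $s,t\in X$.
\end{enumerate}
\end{define}

The empty set blocks no pair, and supersets of blocking sets are blocking.

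\begin{lemma}\label{basic}
\begin{enumerate}
\item A connected set that fails on $ab$ blocks $ab$. A thin set that blocks $ab$ fails on $ab$.
\item Let $Y$ be a minimal set blocking $ab$. Then no vertex of $Y$ is free in $Y+a+b$, and each vertex of $Y$ lies on a path from $a$ to $b$ in $Y+a+b$.
\item If $m$ is free and $X$ does not block $ab$, then the multiplicity on $X+a+b$ stays free when $m_{ab}$ is increased.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For the first claim, contract the set and use \eqref{binom}. For the second, let $X$ be thin and not fail on $ab$. By Lemma \ref{freev}, $(\theta_a,\theta_b)=(\alpha_{ab}^{m_{ab}},0)$ extends by an entry $h(x_*)$ to a vertex $*$ with $m_{*a}=m_{Xa}$ and $m_{*b}=m_{Xb}$. Put $\theta_t:=h(x_t)$ for $t\in X$.

(2) The first claim follows from Lemma \ref{freev}. Let $Y_0\subseteq Y$ consist of the vertices on such paths. Each component of $Y\setminus Y_0$ has at most one neighbor in $Y_0+a+b$. So every derivation on $Y_0+a+b$ extends, with equal entries on each component. Hence $Y_0$ blocks $ab$, and $Y_0=Y$.

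(3) Choose a homogeneous $\theta$ with $\theta_a-\theta_b=\alpha_{ab}^{m_{ab}}$. Then $D(X+a+b)=S\theta\oplus\{\eta\mid\eta_a=\eta_b\}$. Increasing $m_{ab}$ by $r$ replaces $\theta$ by $\alpha_{ab}^r\theta$.
\end{proof}

The next lemma is the main algebraic tool. Related ideals of residues are studied in \cite{AM}.

\begin{lemma}\label{key}
Let $m$ be free, $Y$ a minimal set blocking $ab$, and $k\in Y$. For every $W\subseteq V\setminus Y$ containing $a$ and $b$, there is a homogeneous $\theta\in D(W)$ with
\[
\frac{\theta_a-\theta_b}{\alpha_{ab}^{m_{ab}}}\equiv\prod_{c\in W-a-b}\alpha_{ac}^{m_{kc}}\pmod{\alpha_{ab}} .
\]
\end{lemma}

\begin{proof}
We may assume $V=W\cup Y$. Put $U:=Y+a+b$ and $g:=\prod_{c\notin U}\alpha_{kc}^{m_{kc}}$. For $T\subseteq V$, let $E(T)$ be the dual of $D(T)$. We view it as the set of vectors $\omega$ of rational functions, indexed by $T$, with $\langle\omega,D(T)\rangle\subseteq S$. Extension by zero gives $E(T)\subseteq E(V)$. For $k\in T$, define
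\[
\varphi_T\colon E(T)\to S,\qquad \varphi_T(\omega):=\omega_k\prod_{c\in T-k}\alpha_{kc}^{m_{kc}} .
\]
The map $D(T)\to D(T-k)$ is surjective at every prime of height one, so $\ker\varphi_T=E(T-k)$. On $E(U)$ we have $\varphi_V=g\varphi_U$.

After localization at $\m_U$, all hyperplanes not coming from $U$ disappear and $g$ becomes a unit. So the images of $\varphi_V$ and $\varphi_U$ agree there. The image of $\varphi_U$ is generated by homogeneous polynomials in the differences within $U$, so its associated primes lie in $\m_U$. Therefore $\operatorname{im}\varphi_V\subseteq\operatorname{im}\varphi_U$.

Since $E(V)$ is free, there is a homomorphism $\pi\colon E(V)\to E(U)$ with $\varphi_U\pi=\varphi_V$. It maps $E(V-k)$ into $E(U-k)$. Moreover, $\pi-g$ maps $E(U)$ into $E(U-k)$.

By minimality of $Y$, there is $\eta\in D(U-k)$ with $\eta_a-\eta_b=\alpha_{ab}^{m_{ab}}$. The functional $\langle\pi(\cdot),\eta\rangle$ on $E(V-k)$ is given by some $\theta\in D(V-k)$. The functional $\langle(\pi-g)(\cdot),\eta\rangle$ on $E(U)$ is given by some $\xi\in D(U)$. Comparing them on $E(U-k)$ shows that $\theta=g\eta+\xi$ on $U-k$. Since $Y$ blocks $ab$, we obtain
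\[
(\theta_a-\theta_b)/\alpha_{ab}^{m_{ab}}\equiv g\pmod{\m_U}.
\]
Now restrict $\theta$ to $W$, substitute $x_a$ for every $x_t$ with $t\in Y$, and take the homogeneous component of degree $m_{ab}+\deg g$.
\end{proof}

\begin{cor}\label{wit}
Let $m$ be free and let $X$ block $ab$.
\begin{enumerate}
\item No set that is disjoint from and nonadjacent to $X$ blocks $ab$.
\item For $W\subseteq V\setminus X$ containing $a,b$, there is a homogeneous $\theta\in D(W)$ with $(\theta_a-\theta_b)/\alpha_{ab}^{m_{ab}}\equiv\prod_{c\in W-a-b}\alpha_{ac}^{m_{Xc}}\pmod{\alpha_{ab}}$.
\item Let $c\notin X+a+b$, and let $f$ be below $m$ on $\{a,b,c\}$ with $f_a+f_b=m_{ab}$. Then $m_{Xc}\ge f_c$. If $X$ is minimal, then $m_{kc}\ge f_c$ for every $k\in X$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Lemma \ref{key} to a minimal blocking subset of $X$. In (1) the product equals $1$. For (2), multiply by the missing factors. For (3), compare degrees using Lemma \ref{star}.
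\end{proof}

We call $\theta$ in (2) the \textbf{witness} of $(X,ab)$ on $W$. It has degree $m_{ab}+\sum_{c\in W-a-b} m_{Xc}$ and satisfies $\mu_{ab}=m_{ab}$.

\begin{lemma}[\cite{DFMS}]\label{four}
A positive free multiplicity on four vertices is balanced or has a free vertex.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{DFMS}, either there is a free vertex or $m_{uv}=n_u+n_v+\e_{uv}$ with $n_u\ge0$ and $|\e_{uv}|\le1$. In the latter case, suppose $m_{ij}\ge m_{ik}+m_{jk}+2$. Then $n_k=0$ and $\e_{ij}-\e_{ik}-\e_{jk}\ge2$.

If $k$ is not free, we may assume that it fails on $il$, where $l$ is the fourth vertex. This forces $\e_{ik}=0$, $\e_{kl}=\e_{ij}=1$, and $\e_{il}=\e_{jk}=-1$. Then $(f_i,f_j,f_l):=(n_i-1,n_j-1,n_l)$ is below $m$, and the witness of $(k,il)$ on $\{i,j,l\}$ has degree $|f|$. In Lemma \ref{star} we have $y_i\ne y_l$ and $m_{ij}=f_i+f_j+3$. Hence $n_l=0$ and $m_{jl}=f_j$. Now $m_{lk}=1$, $m_{li}=m_{ki}-1$, and $m_{lj}=m_{kj}$, so $l$ is free.
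\end{proof}

\section{Existence of free vertices}

In this section $m$ is free. Given a connected set $P$, we call distinct $u,w\in\Gamma(P)$ \textbf{partners} if $P$ does not block $uw$. This defines the \textbf{partner graph} of $P$ on $\Gamma(P)$.

\begin{lemma}\label{thin}
Let $Z$ be connected and let $u,w$ be partners for $Z$. If $m_{tw}$ has the same value $n\ge1$ for all $t\in Z$, then $Z$ is thin.
\end{lemma}

\begin{proof}
By Lemma \ref{basic}(3), we may work on $Z+u+w$ with $m_{uw}$ very large. Suppose $m_{tt'}\ge2$ for some $t,t'\in Z$. Replace $Z$ by $t,t'$ and a shortest path from $\{t,t'\}$ to a neighbor of $u$.

If both $t$ and $t'$ are adjacent to $u$, then $\{t,t',u,w\}$ is not balanced and has no free vertex. This contradicts Lemma \ref{four}.

Otherwise exactly one vertex $s\in Z$ is adjacent to $u$, and $u$ blocks $sw$. The set $Z-s$ also blocks $sw$. Indeed, let $\theta\in D(Z+w)$ be homogeneous with $\theta_s-\theta_w=\alpha_{sw}^n$. Then each $\theta_v-\theta_w$ is a constant multiple of $\alpha_{vw}^n$, and all the constants equal $1$ since $Z$ is connected. But $\alpha_{tt'}^2$ does not divide $\alpha_{tw}^n-\alpha_{t'w}^n$. We have thus contradicted Corollary \ref{wit}(1).
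\end{proof}

The following is an analogue of Dirac's lemma on simplicial vertices of chordal graphs.

\begin{prop}\label{dirac}
Let $G$ be $2$-connected, and let $P$ be a connected set with $|\Gamma(P)|\ge2$. If $P$ fails on no pair and its partner graph is connected, then $P$ contains a vertex that is free in $V$.
\end{prop}

\begin{proof}
Put $C:=\Gamma(P)$. We first prove the following claim.
\begin{quote}
$(*)$ Let $u,w$ be partners, and let $v\in P$ satisfy $m_{vw}=m_{Pw}$. If $Y\subseteq P-v$ is a minimal set blocking $vu$, then $m_{Yu}>m_{vu}$.
\end{quote}
Make $m_{uw}$ very large on $Y+v+u+w$, and apply Corollary \ref{wit}(3) with $(f_v,f_u,f_w)=(0,m_{vu},m_{vw})$. This gives $m_{kw}=m_{Pw}$ for all $k\in Y$. By Lemma \ref{basic}(2), $Y+v$ is connected and adjacent to $u$, so it is thin by Lemma \ref{thin}. Hence $Y$ fails on $vu$ and $m_{Yv}=1$, which proves $(*)$.

Order $C$ so that every vertex except the first has an earlier partner. Choose $v\in P$ with $(m_{vc})_{c\in C}$ lexicographically largest. We claim that $m_{vu}=m_{Pu}$ for all $u\in C$.

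Otherwise, let $u$ be the first exception. It is not the first vertex of $C$. Some component of $P-v$ fails on $vu$, so $P-v$ contains a minimal set $Y$ blocking $vu$. By $(*)$, applied with an earlier partner of $u$, some $k\in Y$ has $m_{ku}>m_{vu}$. For $c\in C-u$ we have
\[
m_{uc}\ge m_{Pu}+m_{Pc}-1\ge m_{vu}+m_{vc}.
\]
So Corollary \ref{wit}(3) with $(f_v,f_u,f_c)=(0,m_{vu},m_{vc})$ gives $m_{kc}\ge m_{vc}$. This contradicts the choice of $v$ and proves the claim.

Now $(*)$ shows that $P-v$ blocks no pair $vu$ with $u\in C$. If $P=\{v\}$, then $v$ is free. Otherwise, let $P'$ be a component of $P-v$. It fails on no pair, and $|\Gamma(P')|\ge2$ by $2$-connectedness. Moreover, $v\in\Gamma(P')$ is a partner of every other vertex of $\Gamma(P')$. We conclude by induction on $|P|$.
\end{proof}

\begin{lemma}\label{level}
Let $P$ be connected, let $a\in\Gamma(P)$ have a partner, and let $s,s'\in P$ be distinct.
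\begin{enumerate}
\item If $m_{sa}=m_{s'a}\ge1$, then $m_{ss'}\le1$.
\item If $Y\subseteq P-s-s'$ blocks $ss'$, then $m_{Ya}\ge\min(m_{sa},m_{s'a})$.
\item If $Y\subseteq P-s$ blocks $sa$, then $m_{Ya}>m_{sa}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a'$ be a partner of $a$. They are adjacent, since $P$ does not fail on $aa'$. Let $B$ be the block containing $aa'$ in the graph induced on $P+a+a'$. It contains every neighbor of $a$ in $P$.

If $B\ne\{a,a'\}$, Proposition \ref{dirac} gives a vertex of $B-a-a'$ that is free in $B$. Its neighbors in $B$ form a clique, so deleting it leaves a $2$-connected graph or the edge $aa'$. Repeating this, we see that
\begin{quote}
every nonempty $W\subseteq B-a-a'$ contains a vertex that is free in $W+a$.
\end{quote}
Taking $W=\{s,s'\}$ proves (1).

For (2), we may assume that $m_{sa},m_{s'a}\ge1$ and that $Y$ is minimal. By Lemma \ref{basic}(2), $W:=Y+s+s'$ lies in $B$, and the vertex provided above is not in $Y$. Say it is $s$. A neighbor $t\in Y$ of $s$ then satisfies $m_{ta}\ge m_{sa}+m_{st}-1\ge m_{sa}$.

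For (3), take a counterexample $(s,Y)$ with $|Y|$ smallest. Since $Y$ is adjacent to $a$, we have $m_{sa}\ge1$. As before, $s$ is free in $Y+s+a$, and a neighbor $t\in Y$ of $s$ has $m_{ta}\ge m_{sa}$. Hence $m_{ta}=m_{sa}=:n$. By the choice of $(s,Y)$, the set $Y-t$ does not block $ta$. Take a homogeneous $\theta\in D(Y+a)$ with $\theta_t-\theta_a=\alpha_{ta}^n$, and extend it homogeneously to $s$ by Lemma \ref{freev}. Then $\theta_s-\theta_a$ is a constant multiple of $\alpha_{sa}^n$, and setting $x_s=x_t$ shows that the constant is $1$. So $Y$ does not block $sa$, a contradiction.
\end{proof}

\section{Multiplicities without free vertices}

This section is devoted to the following result.

\begin{prop}\label{balanced}
If $m$ is free, $G$ is $2$-connected, and no vertex is free in $V$, then $m$ is balanced.
\end{prop}

We assume these hypotheses throughout the section. The first three lemmas deal with nonadjacent vertices and are not needed when $G$ is complete.

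A \textbf{separation} is a pair $(P,Q)$ of disjoint, nonadjacent, nonempty connected sets with $\Gamma(P)=\Gamma(Q)=:C$. Then $|C|\ge2$. For $c\in C$, put $p_c:=m_{Pc}\ge1$ and $q_c:=m_{Qc}\ge1$. By Corollary \ref{wit}(1), no pair is blocked by both $P$ and $Q$. In particular, they do not fail on the same pair, and $C$ is a clique.

If a set $X$ fails on $ab$, we can write $m_{ab}=f_a+f_b$ with $0\le f_a<m_{Xa}$ and $0\le f_b<m_{Xb}$. We call $(f_a,f_b)$ a \textbf{splitting} for $(X,ab)$.

\begin{lemma}\label{sep1}
For every separation $(P,Q)$, the partner graph of $P$ is connected, and $P$ fails on some pair.
\end{lemma}

\begin{proof}
By Proposition \ref{dirac}, it is enough to prove connectedness. Suppose that $C$ splits into two nonempty parts such that $P$ blocks every pair meeting both. Then $Q$ blocks none of these pairs, so its partner graph is connected. By Proposition \ref{dirac}, $Q$ fails on a pair $ab$, which must lie in one part. Take $c$ in the other part.

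Since $Q$ fails on neither $ac$ nor $bc$, a splitting $(f_a,f_b)$ together with $f_c:=q_c$ is below $m$. Let $\theta$ be the witness of $(Q,ab)$ on $P+a+b+c$, and apply Lemma \ref{star} to its restriction to $\{a,b,c\}$. Since $y_a\ne y_b$, we may assume $y_a\ne y_c$. Then $(\theta_a-\theta_c)/\alpha_{ac}^{m_{ac}}$ is a polynomial in $x_a,x_b,x_c$ not divisible by $\alpha_{ac}$. It does not lie in $\m_{P+a+c}$, so $P$ does not block $ac$. This is a contradiction.
\end{proof}

\begin{lemma}\label{sep2}
For every separation, $|p_c-q_c|\le1$ for all $c\in C$.
\end{lemma}

\begin{proof}
Let $Q$ fail on $ab$, and let $a,b\in W\subseteq C$. Extend a splitting by $f_c:=q_c$ for $c\in W-a-b$. Take the witness $\theta$ of $(Q,ab)$ on $W\cup P$ and contract $P$ to $*$. The result has degree $|f|$ and still has $\mu_{ab}=m_{ab}$.

If $f$ is below $m$ on $W$, then Lemma \ref{star} applies to $\theta|_W$, with $y_a\ne y_b$. For $u,v\in W$, the difference $\theta_u-\theta_v$ is then independent of $x_*$. It lies in the primary ideal $(\alpha_{*u}^{p_u},\alpha_{*v}^{p_v})$. So \eqref{binom} gives
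\begin{equation}\label{ext}
\mu_{uv}\ge p_u+p_v-1\qquad(u,v\in W).
\end{equation}

We first show that $Q$ has a failing pair $ab$ and a splitting with
\begin{equation}\label{good}
p_a\ge f_a,\qquad p_b\ge f_b,
\end{equation}
and that the same holds with $P$ and $Q$ exchanged.

\emph{Case 1: $Q$ fails on $ab$ and $P$ fails on $ac$ for some $a,b,c$.} By symmetry, we may assume that $Q$ does not fail on $bc$. Then $f$ is below $m$ on $W=\{a,b,c\}$. By \eqref{ext}, $\mu_{ac}>m_{ac}$, so $y_a=y_c\neq y_b$. Thus $\mu_{ab}=f_a+f_b$ and $\mu_{bc}=f_b+f_c$, and we have
\[
p_a+p_b\le f_a+f_b+1,\quad p_b+p_c\le f_b+f_c+1,\quad p_a+p_c\ge f_a+f_c+2 .
\]
These give $f_b\ge p_b\ge1$. By Lemma \ref{star}(ii), $\mu_{ac}=f_a+f_c+1$, and so $m_{ac}=f_a+f_c$. Corollary \ref{wit}(3) for $(P,ac)$ now gives $p_b\ge f_b$. Therefore $(p_a,p_b,p_c)=(f_a+1,f_b,f_c+1)$, and \eqref{good} holds. Also, $(f_a,f_c)$ is a splitting for $(P,ac)$ with $q_a\ge f_a$ and $q_c=f_c$.

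\emph{Case 2: the failing pairs of $P$ are disjoint from those of $Q$.} By Lemma \ref{sep1}, we may let $Q$ fail on $ab$ and $P$ fail on $cc'$. Take $W=\{a,b,c,c'\}$.

Suppose $m_{cc'}>q_c+q_{c'}$. Then $f$ is below $m$, and \eqref{ext} gives $\mu_{cc'}\ge f_c+f_{c'}+2$. So $y$ is constant on $\{c,c'\}\cup\supp f$. One of $a,b$, say $a$, therefore has $y_a\ne y_c$ and $f_a=0$. Then $\mu_{ac}=q_c$ and $\mu_{ac'}=q_{c'}$, so \eqref{ext} gives $p_c\le q_c$ and $p_{c'}\le q_{c'}$. This is impossible, since $P$ fails on $cc'$.

Hence $m_{cc'}=g_c+g_{c'}$ with $0\le g_c\le q_c$ and $0\le g_{c'}\le q_{c'}$. Both $(f_a,g_c,g_{c'})$ and $(f_b,g_c,g_{c'})$ are below $m$. So Corollary \ref{wit}(3) for $(P,cc')$ gives \eqref{good}. The assertion for $P$ follows by symmetry.

It remains to deduce from \eqref{good} that $p_j\le q_j+1$ for all $j\in C$. Since $P$ does not fail on $ab$, we have $p_a\le m_{ab}+1-p_b\le f_a+1\le q_a$. Likewise $p_b\le q_b$.

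Suppose $p_j\ge q_j+2$ for some other $j$. Put $f_j:=q_j$ and $f_*:=0$. One of $P,Q$ does not fail on $aj$, and in either case $m_{aj}\ge f_a+f_j$. The same holds for $b$. Hence $f$ is below the contracted multiplicity on $\{a,b,j,*\}$, and Lemma \ref{star} applies to $\theta$ on this set. Since $m_{*j}\ge f_*+f_j+2$, one of $a,b$, say $a$, has $y_a\ne y_*$ and $f_a=0$. Then $p_a=m_{*a}=0$, a contradiction.
\end{proof}

\begin{lemma}\label{sep3}
If $i$ and $k$ are distinct and nonadjacent, then $m_{ij}\le m_{kj}+1$ for every other vertex $j$.
\end{lemma}

\begin{proof}
Let $(P,Q)$ be a separation. We first show that
\begin{equation}\label{low}
m_{ta}\ge q_a-1\qquad(t\in P,\ a\in C).
\end{equation}
Suppose that $r:=\min_{t\in P}m_{ta}\le q_a-2$. For $c\in C-a$, one of $P,Q$ does not fail on $ac$. So Lemma \ref{sep2} gives
\begin{equation}\label{mac}
m_{ac}\ge q_a+p_c-2\ge r+p_c .
\end{equation}
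By Lemma \ref{sep1}, every vertex of $C$ has a partner for $P$, so Lemma \ref{level} is available.

Let $X$ be a component of $\{t\in P\mid m_{ta}=r\}$. We claim that $X$ fails on some pair $ss'$. If $r\ge1$, then $X$ is thin by Lemma \ref{level}(1), and the claim follows from Lemma \ref{basic}(1) and Proposition \ref{dirac}. If $r=0$, then $a$ is adjacent to every vertex of $\Gamma(X)$. So $X$ and the component of $a$ in $V\setminus\Gamma(X)$ form a separation, and Lemma \ref{sep1} applies.

Every vertex $u\in\Gamma(X)\cap P$ has $m_{ua}>r$. Hence Lemma \ref{level}(2),(3) exclude $s,s'\in P+a$. Also, \eqref{mac} excludes the pairs $ac$ with $c\in C$. We may thus assume that $s'\in C-a$ and $s\ne a$.

If $s\in C$, let $(f_s,f_{s'})$ be a splitting for $(X,ss')$. If $s\in P$, put $(f_s,f_{s'}):=(0,m_{ss'})$; here $m_{ss'}<m_{Xs'}\le p_{s'}$ by Lemma \ref{level}(3). In both cases put $f_a:=r+1$. By \eqref{mac}, $f$ is below $m$ on $\{s,s',a\}$. Corollary \ref{wit}(3) gives $r=m_{Xa}\ge r+1$, which is absurd. This proves \eqref{low}.

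Next we show that $P$ is thin. Let $Q$ fail on $ab$, and extend a splitting by $f=0$ on $P$. By \eqref{low}, $f$ is below $m$ on $P+a+b$. The witness of $(Q,ab)$ on this set has degree $|f|$. In Lemma \ref{star}, $y_a\ne y_b$, and $y$ is constant on the connected set $P$. If $P$ is not thin, then $y$ is constant on $P\cup\supp f$. So one of $a,b$, say $a$, has $f_a=0$ and $y_a\ne y_t$ for all $t\in P$. Then $a$ is not adjacent to $P$, a contradiction.

Finally, let $C$ be a minimal set separating $i$ from $k$. The components $P\ni i$ and $Q\ni k$ of $V\setminus C$ form a separation. If $m_{ij}\ge2$, then $j\in C$, because $P$ is thin. Now \eqref{low}, with $P$ and $Q$ exchanged, gives $m_{kj}\ge p_j-1\ge m_{ij}-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{balanced}]
Suppose that $m$ is not balanced. Then for some $i,j$, the minimum $h_0$ of $h(t):=m_{ti}+m_{tj}$ over $t\neq i,j$ is at most $m_{ij}-2$. Let $X$ be a component of $\{t\mid h(t)=h_0\}$. By Lemma \ref{sep3}, every $t\in X$ is adjacent to both $i$ and $j$. Moreover, $i$ fails on $tj$ and $j$ fails on $ti$.

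Let $s\ne i,j$ be a neighbor of $t\in X$. If $s$ were not adjacent to $i$, Lemma \ref{sep3} would give $m_{sj}\ge m_{ij}-1\ge m_{tj}+2$. Then both $s$ and $i$ would block $tj$, contrary to Corollary \ref{wit}(1). So $s$ is adjacent to $i$, and similarly to $j$.

By Lemma \ref{four}, one of $s,t$ is free in $\{i,j,s,t\}$. If $s$ is free, then $m_{ti}\ge m_{si}+m_{st}-1$ and $m_{tj}\ge m_{sj}+m_{st}-1$. The minimality of $h(t)$ then forces $m_{st}=1$, $m_{si}=m_{ti}$, and $m_{sj}=m_{tj}$. So in either case
\begin{equation}\label{cover}
m_{si}\ge m_{ti}+m_{st}-1,\qquad m_{sj}\ge m_{tj}+m_{st}-1 .
\end{equation}

Applying \eqref{cover} to $s\in X$ shows that $X$ is thin and that $f_i:=m_{ti}$ and $f_j:=m_{tj}$ do not depend on $t\in X$. It then follows from \eqref{cover} that $X$ fails on no pair containing $i$ or $j$. By Lemma \ref{basic}(1) and Proposition \ref{dirac}, $X$ fails on some pair $ab$, which is therefore disjoint from $\{i,j\}$.

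Choose a splitting $(f_a,f_b)$. By \eqref{cover}, $f$ is below $m$ on $\{a,b,i,j\}$, and the witness of $(X,ab)$ on this set has degree $|f|$. In Lemma \ref{star} we have $y_a\ne y_b$ and $m_{ij}\ge f_i+f_j+2$. So one of $a,b$, say $a$, has $f_a=0$ and $y_a\ne y_i=y_j$. Then $m_{ai}=f_i$ and $m_{aj}=f_j$, whence $h(a)=h_0$. Since $a$ is adjacent to $X$, we get $a\in X$, a contradiction.
\end{proof}

\section{Balanced multiplicities}

A balanced multiplicity on three vertices with total $\rho$ has exponents
\begin{equation}\label{wak}
(0,\lfloor\rho/2\rfloor,\lceil\rho/2\rceil).
\end{equation}
This is Wakamiko's theorem \cite{Wak}, and it is clear when some entry is zero.

The next lemma is essentially the theorem of \cite{ANN}, and the proof follows the method used there. We include it because we allow zero multiplicities and because the hypotheses in \cite{ANN} were later corrected.

\begin{lemma}\label{suff}
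A multiplicity of ANN type is free. Its exponents are $0$ and $\sum_un_u+\sum_{u<v}\e_{uv}$, where $v$ runs over all vertices but the first.
\end{lemma}

\begin{proof}
We use induction on $|V|$ and then on the number of nonzero $\e_{ij}$. For $\e=0$, apply Lemma \ref{star}(1). Otherwise, let $v$ be the last vertex for which $L:=\{u\mid\e_{vu}\ne0\}$ is nonempty. Call $u\in L$ \emph{removable} if there is no $w$ with $\e_{uw}=\e_{vu}=-\e_{vw}$.

A removable vertex exists. If not, let $w$ be the last vertex of $L$ and put $\sigma=\e_{vw}$. There are $b,u\in L$ with $\e_{vb}=-\sigma$, $\e_{wb}=\sigma$, $\e_{vu}=\sigma$, and $\e_{bu}=-\sigma$. By (E1) at $v$, $\e_{wu}=\sigma$. Then (E1) at $w$ gives $\e_{bu}=\sigma$, a contradiction.

Observe that $m_{ij}\ge m_{ik}+m_{jk}+2$ holds exactly when $n_k=0$ and, up to exchanging $i$ and $j$,
\begin{equation}\label{pat}
(\e_{ij},\e_{ik},\e_{jk})\in\{(1,0,-1),\ (1,-1,-1),\ (0,-1,-1)\}.
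\end{equation}
If some $u$ has $\e_{vu}=-1$ and $n_u=0$, choose it. It is removable, since the second pattern does not occur. Otherwise choose any removable $u$. Put $\sigma:=\e_{vu}$, and let $\e'$ and $m'$ be obtained by replacing $\e_{vu}$ with $0$.

By removability and (E1), $\e'$ is signed-eliminable for the same order. We check that $m'$ is balanced. A new pattern \eqref{pat} must have $vu$ as its zero entry. The first pattern would violate (E2) for $\e'$ at $v$. The third would give $k\neq u$ with $n_k=0$ and $\e_{vk}=\e_{uk}=-1$. Then $n_u=0$ by our choice of $u$, and $m_{uk}=-1$, which is absurd. So $m'$ is of ANN type, and the lemma holds for it by induction.

Consider the Euler restriction $m^*$ to $x_v=x_u$ of the larger of $m$ and $m'$ \cite{ATW2}. We label the merged vertex by $u$. Pairs not containing $u$ keep their multiplicity. The number $m^*_{uc}$ is the exponent on $\{v,u,c\}$ that stays unchanged between $m$ and $m'$. By \eqref{wak},
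\[
m^*_{uc}=n_v+n_u+n_c+\left\lfloor\frac{\max(\sigma,0)+\e_{vc}+\e_{uc}}2\right\rfloor .
\]
By (E1), (E2), and removability, $\e_{vc}\in\{\e_{uc},\e_{uc}-\sigma\}$. So the last term equals $\e_{uc}$. Thus $m^*$ is of ANN type on $V-v$, with the same $\e$ and with $n_u$ replaced by $n_u+n_v$. By induction, it is free, and its exponents are those of $m'$ with the one belonging to $v$ omitted. The addition-deletion theorem \cite[Theorem 0.8]{ATW2} shows that $m$ is free, and that its exponents are those of $m'$ with this one changed by $\sigma$.
\end{proof}

\begin{lemma}\label{nec}
A balanced free multiplicity is of ANN type.
\end{lemma}

\begin{proof}
For $U\subseteq V$, let $DV(U)$ be the sum of $(m_{ij}-m_{js}+m_{st}-m_{ti})^2$ over all four-cycles $ijst$ of the complete graph on $U$. Let $o(U)$ be the number of triples in $U$ with odd total multiplicity. Consider the condition
\begin{equation}\label{dv}
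DV(U)\le(|U|-1)\,o(U)\quad\text{for all $U$ with }|U|\ge4 .
\end{equation}
DiPasquale \cite[Sections 4 and 5]{DiP} proved two facts about a positive balanced multiplicity satisfying \eqref{dv}. It can be written as $n_i+n_j+\e_{ij}$ with $n_i\ge0$ and $|\e_{ij}|\le1$. Moreover, the family $\e$ in any such expression is signed-eliminable.

His derivation of \eqref{dv} from freeness \cite[Section 3]{DiP} also applies when zeros are present, as we now recall. Put $r=|U|-1$, and let $M$ be the total multiplicity on $U$. Let $\Lambda$ be the sum of $\lfloor\rho^2/4\rfloor$ over all triples in $U$, with $\rho$ their total, plus the sum of $m_{ij}m_{st}$ over all unordered pairs of disjoint pairs in $U$. Expanding both sides gives
\[
4r\left(\Lambda-\binom r2\frac{M^2}{r^2}\right)=DV(U)-r\,o(U).
\]
By \eqref{wak} and \cite[Corollary 4.6]{ATW1}, $\Lambda$ is the second elementary symmetric function of the $r$ exponents of $D(U)$ that remain after one zero is dropped. These have sum $M$, so the left side is at most $0$. This proves \eqref{dv} for $m$.

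Condition \eqref{dv} is unchanged when $m$ is replaced by the positive balanced multiplicity $m+2$. Hence $m_{ij}=n_i+n_j+\e_{ij}$ with $n_i\ge-1$ and $|\e_{ij}|\le1$. We now remove the negative values one at a time.

Suppose $n_v=-1$. If $\e_{vi}=-1$ for some $i$, then balancedness gives $\e_{ij}\le\e_{vj}-2$ for all $j\ne i,v$. So $\e_{ij}=-1$ and $\e_{vj}=1$. Also $n_i=m_{vi}+2\ge2$. We may thus lower $n_i$ by one and raise every entry of $\e$ at $i$ by one. After this, all $\e_{vj}$ are nonnegative, so we may raise $n_v$ to $0$ and lower every $\e_{vj}$ by one.

We arrive at an expression with all $n_i\ge0$. The second fact, applied to $m+2$, shows that its $\e$ is signed-eliminable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
Up to trivial factors, the multiarrangement is the product of those of the blocks of $G$. So we may assume that $G$ is a single block. By Lemma \ref{freev}, $m$ is free if and only if its restriction to the core is free. The neighbors of a free vertex form a clique, so a nonempty core is again $2$-connected.

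If the core is nonempty and free, then it is balanced by Proposition \ref{balanced}, and hence of ANN type by Lemma \ref{nec}. The converse and the exponents follow from Lemmas \ref{freev} and \ref{suff}.
\end{proof}

\section{Freeness of the deformations}

We first treat three vertices. The count in the proof is a variant of Pollard's inequality \cite{Pol}.

\begin{lemma}\label{tri}
If $|V|=3$, then $\c\A(A)$ is free if and only if conditions {\rm(1)} and {\rm(2)} of Theorem \ref{mainA} hold.
\end{lemma}

\begin{proof}
Let $X=A_{ij}$, $Y=A_{jk}$, $Z=A_{ki}$ have sizes $a,b,c$. Let $\tau$ be the number of triples in $X\times Y\times Z$ with sum zero. The second Betti number of $\A(A)$ is $b_2=ab+bc+ca-\tau$. Let $(0,d_1,d_2)$ be the exponents of $m$. By Yoshinaga's criterion \cite{Yos}, $b_2\ge d_1d_2$, with equality exactly when the cone is free.

If $k$ does not fail on $ij$, then $\{d_1,d_2\}=\{a,b+c\}$ by Lemma \ref{freev}. So freeness means $\tau=bc$, that is, $A_{ik}+A_{kj}\subseteq A_{ij}$.

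Now suppose that all three vertices fail. Then $a+b-c$, $b+c-a$, and $c+a-b$ are at least $2$. By \eqref{wak},
\[
\tau\le T:=ab+bc+ca-\lfloor(a+b+c)^2/4\rfloor ,
\]
and we must show that $\tau=T$ is equivalent to (2). The additive group generated by $X,Y,Z$ is torsion-free, so we may order it. We use induction on $a+b+c$.

If $a=b=c=2$, then $T=3$. Three of the four sums of an element of $X$ and an element of $Y$ lie in $-Z$ exactly when $X$ and $Y$ have the same difference and $-Z$ consists of the middle sum and an extreme one. This is (2).

Otherwise we may assume $a+b-c\ge3$, so that $a,b\ge3$. Put $X':=X\setminus\{\max X\}$ and $Y':=Y\setminus\{\min Y\}$, and define $\tau',T'$ for $(X',Y',Z)$. Then $\tau'\le T'=T-c$. The sums that use $\max X$ or $\min Y$ are pairwise distinct, so $\tau\le\tau'+c$.

We have $\tau'=T'$ if and only if $(X',Y',Z)$ has the form described in (2). For $a+b-c\ge4$ this is the induction hypothesis. For $a+b-c=3$, the equality $\tau'=T'$ means $X'+Y'=-Z$, and the assertion is the equality case of $|X'+Y'|\ge|X'|+|Y'|-1$.

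Suppose $\tau=T$. Then $(X',Y',Z)$ has the form in (2). By symmetry, so does the triple obtained by removing $\min X$ and $\max Y$. Since $a,b\ge3$, both $X$ and $Y$ are progressions with the same difference as $Z$. Passing to $(X',Y',Z)$ changes neither the sum of the means nor the parity of the total size. So (2) holds.

Conversely, if (2) holds, then $\tau'=T'$. The sums that use $\max X$ or $\min Y$ fill out $X+Y$, which contains $-Z$. Hence $\tau=\tau'+c=T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainA}]
The Ziegler restriction of $\c\A(A)$ to $\{z=0\}$ is the multiplicity $m$. By \cite{Zie} and \cite[Theorem 5.1]{AY}, the cone is free if and only if $m$ is free and the localization at every flat of codimension three contained in $\{z=0\}$ is free. The exponents are then $1$ and those of $m$.

Such a localization comes from two disjoint edges or from three vertices. In the first case it is the cone over a grid of lines, which is free. So the theorem follows from Lemma \ref{tri} and Theorem \ref{mainB}.
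\end{proof}

\begin{proof}[Proof of Corollary \ref{ss}]
By \cite{Zas,LWZ}, the cone is supersolvable if and only if every block can be ordered so that $A_{ik}+A_{kj}\subseteq A_{ij}$ whenever $i$ and $j$ come after $k$. For nonempty sets we have $|A_{ik}+A_{kj}|\ge m_{ik}+m_{kj}-1$. So this inclusion implies that $k$ does not fail on $ij$. For a free cone, the converse is condition (1) of Theorem \ref{mainA}. Hence such an ordering exists exactly when the core is empty.
\end{proof}

Finally, we recover the freeness criterion of Theorem \ref{ish}. In the $N$-Ish arrangement, if $|N_i|\le|N_j|$, then $i$ does not fail on $1j$. So condition (1) gives $N_i\subseteq N_j$, and freeness forces $N$ to be a nest. Conversely, a nest satisfies (1), and (2) is vacuous. Deleting the vertices $j\ge2$ in increasing order of $|N_j|$ shows that all cores are empty, so the cone is free and supersolvable.

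\end{document}
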